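# Fixed points exclude Mal'cev chains: the lambda calculus is order-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Plotkin conjectured that some non-trivial combinatory algebra cannot be embedded in any non-trivially ordered one. Selinger asked whether some consistent λ-theory fails to be the theory of a non-trivially ordered model. Both questions reduce to the consistency of a chain of $n$ generalized Mal'cev operators, which was known to fail for $n\le 2$. We prove that it fails for every $n$, already in combinatory logic. Hence Plotkin's conjecture is false, and every consistent λ-theory is the theory of a non-trivially ordered λ-model. The proof takes place in a clone and uses only the existence of parametrized fixed points. It therefore gives ordered models for every non-trivial second-order algebraic theory, in the sense of Fiore and Mahmoud, that has a fixed-point operator. We also determine exactly which systems of idempotent identities are consistent with combinatory logic.

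## 1. Introduction

### The problem

A *combinatory algebra* is a set with a binary application and elements $\mathsf K,\mathsf S$ satisfying $\mathsf Kxy=x$ and $\mathsf Sxyz=xz(yz)$. It is *non-trivial* if it has more than one element. It is *non-trivially ordered* if it carries a partial order, other than equality, for which application is monotone in both arguments. A *λ-theory* is a congruence on λ-terms containing αβ-conversion. It is *consistent* if it does not equate all terms.

Scott's models of the λ-calculus and their many variants are built from partial orders. Two questions from the 1990s ask whether such an order is always available.

* **Plotkin's conjecture** [8]. There is a non-trivial combinatory algebra that is *absolutely unorderable*, meaning that it embeds in no non-trivially ordered combinatory algebra.
* **Selinger's order-incompleteness problem** [10]. Is there a consistent λ-theory that is not the theory of any non-trivially ordered model?

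Selinger [10] reduced both questions to the consistency, for some $n\ge1$, of the *generalized Mal'cev identities*

$$
\begin{aligned}
M_1(x,y,y)&=x,\\
M_i(x,x,y)&=M_{i+1}(x,y,y)\qquad(1\le i<n),\\
M_n(x,x,y)&=y.
\end{aligned}\tag{$H_n$}
$$

By a theorem of Hagemann and Mitschke [6], a variety has terms satisfying $(H_n)$ if and only if it is congruence $(n+1)$-permutable.

### Previous results

The identities $(H_n)$ were shown to be inconsistent with the λ-calculus for $n=1$ by Plotkin and Simpson, and for $n=2$ by Plotkin and Selinger; see [10]. To our knowledge, every case $n\ge3$ was open.

A fixed-point combinator satisfying the diagonal identity $\mu x.\mu y.fxy=\mu x.fxx$ would give inconsistency for all $n$ [10, Lemma 3.6]. However, Endrullis, Hendriks, Klop and Polonsky [3] proved that no fixed-point combinator satisfies this identity up to β-conversion.

Several results pointed towards incompleteness.

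* Plotkin [8] constructed a model that admits no non-trivial order. Selinger [10] proved the same for the open and closed term algebras of λβ and λβη.
* Salibra [9] proved that some consistent λ-theory is not the theory of any ordered model with a least element.
* Carraro and Salibra [2] proved the consistency of the subtractive identities $s(x,x)=\Omega$ and $s(x,\Omega)=x$. This gives combinatory algebras such that, in every ordered extension, $\Omega$ is comparable only with itself. Their paper records both questions above as open.

In the other direction, Lusin and Salibra [7] constructed ordered extensions for a wide class of combinatory algebras.

### New results

In this paper, a *clone on a non-empty set* $A$ is a set of finitary operations on $A$ that contains the projections and all constants and is closed under composition. An operation $s(\mathbf x)$ *solves* the equation $z=t(\mathbf x,z)$ if

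$$s(\mathbf x)=t(\mathbf x,s(\mathbf x))\quad\text{for all }\mathbf x .$$

A clone $\mathcal C$ *has fixed points* if for each $t(\mathbf x,z)\in\mathcal C$ some $s\in\mathcal C$ solves $z=t(\mathbf x,z)$. The tuple $\mathbf x$ may be empty. We assume no uniqueness, and no relation between the solutions of different equations.

**Theorem 1.** *Let $\mathcal C$ be a clone on $A$ that has fixed points. If $\mathcal C$ contains operations satisfying $(H_n)$ for some $n\geq1$, then $|A|=1$.*

The next two theorems answer the two questions.

**Theorem 2.** *Let $A$ be a non-trivial combinatory algebra.*

1. *For no $n$ does $A$ have polynomial operations satisfying $(H_n)$. In particular, $(H_n)$ is inconsistent with combinatory logic and with λβ for every $n$.*
2. *$A$ is a retract of a non-trivially ordered combinatory algebra in the variety generated by $A$.*

**Theorem 3.** *Let $\mathcal T$ be a consistent λ-theory and $P$ a non-empty poset. There is a λ-model $D$ with a partial order such that:*

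1. *the equational theory of $D$ is exactly $\mathcal T$;*
2. *application is monotone, and so is abstraction: if $ad\le bd$ for all $d\in D$, then $\mathbf 1a\le\mathbf 1b$, where $\mathbf 1=\lambda xy.xy$;*
3. *$P$ order-embeds in $D$.*

*If $\mathcal T$ contains η, then $D$ is extensional.*

By the results quoted above, one cannot also require a least element, or require the order to be non-trivial on the denotations of closed terms.

Theorem 4 extends the existence of ordered models to arbitrary second-order theories with a fixed-point operator. Theorem 5 shows that a system of idempotent identities can hold in a non-trivial combinatory algebra exactly when monotone Boolean functions can satisfy it.

### Method

The viewpoint comes from Fiore and Mahmoud [4], building on [5]. They describe a calculus with binders as a cartesian category generated by an exponentiable object $U$. Its models are clones with extra operators, and they can be taken in any cartesian category.

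We use this in two ways. First, we pass to the underlying clone and keep only the solutions supplied by the fixed-point binder. No analysis of reduction is then needed. Second, the functors $U^k\Rightarrow(-)$ adjoin indeterminates to a model while respecting all binders, which produces models in posets.

The new argument is the induction in Section 2. Its use of nested fixed points develops the Plotkin–Simpson argument for $n=1$. The passage from the failure of $(H_n)$ to a non-trivial order follows Selinger [10], and we give it in full in each setting.

## 2. Proof of Theorem 1

Fix a clone $\mathcal C$ on $A$ that has fixed points, and $M_1,\dots,M_n\in\mathcal C$ satisfying $(H_n)$. Since $\mathcal C$ contains the constants, fixing some arguments of an operation of $\mathcal C$ gives another operation of $\mathcal C$.

Put $d_0(x,y)=x$ and $d_i(x,y)=M_i(x,x,y)$ for $1\le i\le n$. Then

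$$
M_i(x,y,y)=d_{i-1}(x,y),\qquad M_i(x,x,y)=d_i(x,y),\qquad d_n(x,y)=y. \tag{1}
$$

By induction on $i$, we have $d_i(x,x)=x$.

For $a\in A$, write $\overline a$ for a tuple $(a,\dots,a)$ of the length required by the context. For a binary operation $e$, define its iterates in the second argument by

$$e^{[0]}(x,z)=z,\qquad e^{[k+1]}(x,z)=e\bigl(x,e^{[k]}(x,z)\bigr).$$

**Definition.** An operation $E(\mathbf u,z)\in\mathcal C$ is *pinning* if the following holds for every unary $g\in\mathcal C$, every $S(\mathbf u)\in\mathcal C$ and every $a\in A$:

$$
\text{if $S$ solves } z=g(E(\mathbf u,z))\text{ and } g(a)=a,\text{ then } S(\overline a)=a .
$$

A binary operation $e$ is *flat* if $e(x,x)=x$ for all $x$, and there is a pinning $E$ with $e(x,z)=E(\overline x,z)$ for all $x,z$.

The first projection $d_0$ is flat. Indeed, take $E(u,z)=u$. A solution of $z=g(E(u,z))$ must be $S=g$, so $S(a)=a$ whenever $g(a)=a$.

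We shall move flatness along the chain $d_0,\dots,d_n$, passing to an $n$-fold iterate at each step. The main lemma uses a flat operation to build an equation whose only possible solution is a prescribed fixed point of $g$.

**Lemma 2.1.** *Let $e$ be flat, let $g\in\mathcal C$ be unary, and let $g(a)=a$. There are unary operations $c_0,\dots,c_{n-1}\in\mathcal C$ such that every $b\in A$ with*

$$
b=g\Bigl(e\bigl(c_0(b),\,e(c_1(b),\dots e(c_{n-1}(b),b)\dots)\bigr)\Bigr) \tag{2}
$$

*satisfies $b=c_0(b)=\dots=c_{n-1}(b)=a$.*

*Proof.* Choose a pinning $E(\mathbf u,z)$ with $e(x,z)=E(\overline x,z)$.

*Construction.* Let $\mathbf u_0,\dots,\mathbf u_{n-1}$ be disjoint tuples of variables, each of the same length as $\mathbf u$. Define $G_0(z)=g(z)$ and, for $1\le j\le n$,

$$
G_j(\mathbf u_0,\dots,\mathbf u_{j-1},z)=G_{j-1}\bigl(\mathbf u_0,\dots,\mathbf u_{j-2},E(\mathbf u_{j-1},z)\bigr).
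$$

For $1\le j\le n$, choose $T_j(\mathbf u_0,\dots,\mathbf u_{j-1},v,y)\in\mathcal C$ solving

$$
z=M_j\bigl(G_j(\mathbf u_0,\dots,\mathbf u_{j-1},z),\,v,\,y\bigr). \tag{3}
$$

We now define $c_j(y)$ and $f_j(y,z)$ in $\mathcal C$ by recursion on $j=0,\dots,n$. Put $c_0(y)=a$ and $f_0(y,z)=g(z)$, and let $\mathbf p_0(y)$ be the empty tuple. For $j\ge1$, put

$$
\mathbf p_j(y)=\bigl(\overline{c_0(y)},\dots,\overline{c_{j-1}(y)}\bigr),\qquad f_j(y,z)=G_j(\mathbf p_j(y),z),
$$

and choose $c_j(y)\in\mathcal C$ solving

$$
z=T_j\bigl(\mathbf p_j(y),\,f_j(y,z),\,y\bigr).
$$

*Basic equations.* Fix $b$ satisfying (2). Abbreviate $c_j(b)$, $\mathbf p_j(b)$ and $f_j(b,z)$ to $c_j$, $\mathbf p_j$ and $f_j(z)$. For $1\le j\le n$, the definitions give

$$
f_j(z)=f_{j-1}\bigl(e(c_{j-1},z)\bigr) \tag{4}
$$

and

$$
c_j=T_j\bigl(\mathbf p_j,f_j(c_j),b\bigr). \tag{5}
$$

By (4), hypothesis (2) says that $f_n(b)=b$.

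Evaluate (3) at the parameters $(\mathbf p_j,f_j(c_j),b)$. By (5), the value of $T_j$ there is $c_j$. Hence $c_j=M_j(f_j(c_j),f_j(c_j),b)$, that is,

$$
c_j=d_j\bigl(f_j(c_j),b\bigr). \tag{6}
$$

Equation (6) also holds for $j=0$, where it says $a=g(a)$.

*Downward induction.* We prove, for $j=n,n-1,\dots,0$, that

$$
c_j=b\quad\text{and}\quad f_j(b)=b. \tag{7}
$$

For $j=n$, the first equality follows from (6) and $d_n(x,y)=y$. The second is the hypothesis.

Suppose (7) holds for some $j\ge1$. Then $f_j(c_j)=b$, so (5) becomes

$$
b=T_j(\mathbf p_j,b,b). \tag{8}
$$

Define operations of $\mathcal C$ by

$$
S(\mathbf u)=T_j(\mathbf p_{j-1},\mathbf u,b,b),\qquad h(w)=d_{j-1}\bigl(f_{j-1}(w),b\bigr).
$$

By (3) and (1), for every $\mathbf u$,

$$
S(\mathbf u)=M_j\Bigl(f_{j-1}\bigl(E(\mathbf u,S(\mathbf u))\bigr),b,b\Bigr)=h\bigl(E(\mathbf u,S(\mathbf u))\bigr).
$$

By (6) at index $j-1$, we have $h(c_{j-1})=c_{j-1}$. Since $E$ is pinning, $S(\overline{c_{j-1}})=c_{j-1}$. On the other hand, $S(\overline{c_{j-1}})=T_j(\mathbf p_j,b,b)=b$ by (8). Thus $c_{j-1}=b$. Now (4) gives

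$$
f_{j-1}(b)=f_{j-1}(e(b,b))=f_j(b)=b .
$$

This proves (7) for $j-1$.

So $c_j=b$ for every $j$. Since $c_0=a$, the lemma follows. ∎

**Lemma 2.2.** *Let $N\in\mathcal C$ be ternary, and put $e(x,y)=N(x,y,y)$ and $e'(x,y)=N(x,x,y)$. If $e$ is flat, then $(e')^{[n]}$ is flat.*

*Proof.* Let $\mathbf u=(x_0,y_0,\dots,x_{n-1},y_{n-1})$ and define

$$
E'(\mathbf u,z)=N\bigl(x_0,y_0,N(x_1,y_1,\dots N(x_{n-1},y_{n-1},z)\dots)\bigr).
$$

Then $E'(\overline x,z)=(e')^{[n]}(x,z)$. Also $(e')^{[n]}(x,x)=x$, because $N(x,x,x)=e(x,x)=x$. It remains to show that $E'$ is pinning.

Let $g\in\mathcal C$ be unary with $g(a)=a$, and let $S\in\mathcal C$ solve $z=g(E'(\mathbf u,z))$. Take $c_0,\dots,c_{n-1}$ from Lemma 2.1, applied to $e$, $g$ and $a$. Define

$$
w_n(y)=y,\qquad w_j(y)=e\bigl(c_j(y),w_{j+1}(y)\bigr)\quad(0\le j<n),
$$

and

$$
\mathbf q(y)=\bigl(c_0(y),w_1(y),\;c_1(y),w_2(y),\;\dots,\;c_{n-1}(y),w_n(y)\bigr).
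$$

We have $N(c_j(y),w_{j+1}(y),w_{j+1}(y))=w_j(y)$. Evaluating $E'$ from the inside out therefore gives

$$
E'(\mathbf q(y),y)=w_0(y).
$$

The unary operation $y\mapsto S(\mathbf q(y))$ belongs to $\mathcal C$, so it has a fixed point $b$. Then

$$
b=S(\mathbf q(b))=g\bigl(E'(\mathbf q(b),S(\mathbf q(b)))\bigr)=g\bigl(E'(\mathbf q(b),b)\bigr)=g(w_0(b)).
$$

This is equation (2). By Lemma 2.1, $b=a$ and $c_j(b)=a$ for all $j$. Since $e(a,a)=a$, also $w_j(b)=a$ for all $j$. Hence $\mathbf q(b)=\overline a$, and $S(\overline a)=b=a$. ∎

**Lemma 2.3.** *For $1\le i\le n$ and $k\ge0$, there is a ternary $N_k\in\mathcal C$ with*

$$
N_k(x,y,y)=d_{i-1}^{[k]}(x,y),\qquad N_k(x,x,y)=d_i^{[k]}(x,y).
$$

*Proof.* Put $N_0(x,y,z)=z$ and

$$
N_{k+1}(x,y,z)=M_i\bigl(x,\,N_k(x,y,y),\,N_k(x,y,z)\bigr).
$$

The claim is clear for $k=0$. Assume it for $k$. In particular $N_k(x,x,x)=x$. By (1),

$$
\begin{aligned}
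N_{k+1}(x,y,y)&=d_{i-1}\bigl(x,N_k(x,y,y)\bigr)=d_{i-1}^{[k+1]}(x,y),\\
N_{k+1}(x,x,y)&=M_i\bigl(x,x,N_k(x,x,y)\bigr)=d_i^{[k+1]}(x,y).
\end{aligned}
$$

This is the claim for $k+1$. ∎

*Proof of Theorem 1.* We show by induction that $d_i^{[n^i]}$ is flat for $0\le i\le n$. The case $i=0$ was noted above. Suppose that $d_{i-1}^{[k]}$ is flat, where $k=n^{i-1}$. Apply Lemma 2.2 to the operation $N_k$ of Lemma 2.3. It shows that $(d_i^{[k]})^{[n]}=d_i^{[n^i]}$ is flat.

Every iterate of $d_n$ is the second projection, so $e(x,z)=z$ is flat. Apply Lemma 2.1 to this $e$, to the identity map $g$, and to any $a\in A$. Equation (2) then reads $b=b$. Hence every $b\in A$ equals $a$. ∎

## 3. Combinatory algebras

*Proof of Theorem 2.* (1) The polynomial operations of $A$ form the clone generated by application and the constants. Let $t(\mathbf x,z)$ be a polynomial. Bracket abstraction gives a polynomial $W(\mathbf x)$ with

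$$W(\mathbf x)\,w=t(\mathbf x,ww)\quad\text{for all }\mathbf x,w.$$

Then $s(\mathbf x)=W(\mathbf x)\,W(\mathbf x)$ solves $z=t(\mathbf x,z)$. So this clone has fixed points, and Theorem 1 applies.

Now suppose that an equational extension of combinatory logic or of λβ proves $(H_n)$, with $M_i(x,y,z)$ read as $M_i\,x\,y\,z$ for closed terms or new constants $M_i$. Its open term algebra is a combinatory algebra with polynomial operations satisfying $(H_n)$. That algebra is therefore trivial, so the extension is inconsistent.

(2) Let $R$ be the set of binary polynomial operations of $A$. Under pointwise application it is a subalgebra of the power $A^{A\times A}$. For $p,q\in R$, write $p\to q$ if there is a ternary polynomial $h$ with

$$
p(x,y)=h(x,x,y),\qquad q(x,y)=h(x,y,y).
$$

This relation is reflexive: take $h(x,w,y)=p(x,y)$. If $h$ witnesses $p\to q$ and $h'$ witnesses $p'\to q'$, then the pointwise application $hh'$ witnesses $pp'\to qq'$. Hence the transitive closure $\preceq$ of $\to$ is a preorder compatible with application.

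Let $B$ be the quotient of $R$ by ${\preceq}\cap{\succeq}$. It is a partially ordered combinatory algebra in the variety generated by $A$.

The constant operations give a homomorphism $A\to B$. Fix $a\in A$. If $p\to q$, then $p(a,a)=q(a,a)$. So $[p]\mapsto p(a,a)$ is a well-defined homomorphism $B\to A$, and it is left inverse to the first one.

Write $x,y\in R$ for the two projections. The polynomial $h(x,w,y)=w$ shows that $x\to y$. If also $y\preceq x$, there is a chain

$$
y=p_n\to p_{n-1}\to\dots\to p_0=x
$$

with $n\ge1$. Let $M_i$ witness $p_i\to p_{i-1}$. Then $M_i(x,x,y)=p_i$ and $M_i(x,y,y)=p_{i-1}$. These equations give $(H_n)$, contrary to part (1). Therefore $[x]<[y]$ in $B$. ∎

## 4. Second-order algebraic theories

We recall what we need from [4]. A second-order algebraic theory is a cartesian category $\mathcal M$ with a distinguished exponentiable object $U$. Its objects are the finite products of the objects $U^k\Rightarrow U$. A *model* in a cartesian category is a functor from $\mathcal M$ that preserves finite products.

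For a model $F$ in sets, the sets $C_k=F(U^k\Rightarrow U)$ form an abstract clone [4, §7.3]. Thus $C_k$ contains $k$ variables, and there are substitution maps $C_k\times C_m^k\to C_m$ obeying the unit and associativity laws. Call $F$ *non-trivial* if the two variables in $C_2$ are distinct. A model in the category of posets amounts to a model in sets with partial orders for which substitution and all operators, including the binding ones, are monotone [4, §7.5].

A *fixed-point operator* in $\mathcal M$ is a morphism $\mu\colon(U\Rightarrow U)\to U$ with $\mathrm{ev}\circ\langle\mathrm{id},\mu\rangle=\mu$. Syntactically, it is a definable binder satisfying the single second-order equation

$$\mu z.\,\mathsf m[z]\equiv\mathsf m[\mu z.\,\mathsf m[z]].$$

**Theorem 4.** *Let $\mathcal M$ be a second-order algebraic theory with a fixed-point operator, and let $F$ be a non-trivial model in sets. There is a model $G$ in posets such that the order on $G(U)$ is not equality, and $F$ is a retract of the underlying set-valued model of $G$.*

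*Proof.* Put $F_k(X)=F(U^k\Rightarrow X)$. The functor $U^k\Rightarrow(-)$ is a right adjoint, so $F_k$ is a model. We have $F_0\cong F$ and $F_k(U)=C_k$. A function from $k$ variables to $l$ variables induces a natural transformation $F_k\to F_l$, which we write as a renaming of variables.

*Step 1: no elements of $C_3$ satisfy $(H_n)$.* Given $t\in C_{k+1}\cong F_k(U\Rightarrow U)$, put $s=F_k(\mu)(t)\in C_k$. The map $F_k(\mathrm{ev})$ is substitution for the last variable. Applying $F_k$ to the equation for $\mu$ therefore gives $t(\mathbf x,s)=s$.

Each element of $C_k$ acts by substitution as a $k$-ary operation on the set $A=C_2$, and this action respects variables and composition. The operations obtained from these by fixing some arguments form a clone on $A$. By the previous paragraph, this clone has fixed points. Since $|A|\ge2$, Theorem 1 proves the claim.

*Step 2: the ordered model.* On $F_2(X)$, let $\to$ consist of the pairs

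$$
h(x,x,y)\to h(x,y,y),\qquad h\in F_3(X).
$$

This relation is reflexive, since an element of $F_2(X)$ can be given a dummy middle variable. By naturality of renaming, it is preserved by $F_2(f)$ for every morphism $f$ of $\mathcal M$. Let $\preceq$ be its transitive closure, and let $G(X)$ be the poset quotient of $(F_2(X),\preceq)$. Then $G$ is a functor into posets.

Since $F_3$ preserves products, the relation $\to$ on $F_2(X\times Y)\cong F_2(X)\times F_2(Y)$ is the product of the relations on the factors. By reflexivity, two chains can be padded to the same length, so the same is true of $\preceq$. Thus $G$ preserves binary products. It also preserves the terminal object, so it is a model.

*Step 3: the retraction.* Applying $\mu$ to the name of the identity gives a point $\omega\colon1\to U$. Evaluation at $(\omega,\omega)$ is a natural transformation $F_2\to F_0$, left inverse to the map $F_0\to F_2$ that adds two dummy variables. It sends both $h(x,x,y)$ and $h(x,y,y)$ to the evaluation of $h$ at $(\omega,\omega,\omega)$. It therefore factors through $G$, and $F$ is a retract of $G$.

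*Step 4: the order is non-trivial.* The middle variable of $C_3$ witnesses $x\to y$ in $C_2$. As in Section 3, the witnesses of a chain from $y$ to $x$ would satisfy $(H_n)$. By Step 1 there is no such chain, so $[x]<[y]$ in $G(U)$. ∎

## 5. Order-completeness of the λ-calculus

The second-order theory of the λ-calculus has the fixed-point operator $Y(\lambda z.\,\mathsf m[z])$, so Theorem 4 applies to it. To obtain a λ-model with a prescribed theory and a prescribed subposet, we carry out the same construction on terms, with one indeterminate for each element of $P$.

We use the standard open term model [1, §5.2]. If $\sim$ is a congruence containing αβ-conversion on the λ-terms over some set of constants, then the $\sim$-classes form a λ-model. A term is interpreted in an environment by substituting representatives for its free variables.

*Proof of Theorem 3.* Let $\Lambda(P)$ be the set of λ-terms with a new constant $\underline p$ for each $p\in P$. Extend $=_{\mathcal T}$ to $\Lambda(P)$ by treating these constants as distinct fresh variables that are never bound. The extension is a congruence and agrees with $\mathcal T$ on pure terms. It is preserved by capture-avoiding substitution for variables and for the new constants.

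Write $s\to t$ if there are $R\in\Lambda(P)$ and $p\le q$ in $P$ with

$$
s=_{\mathcal T}R\,\underline p,\qquad t=_{\mathcal T}R\,\underline q .
$$

Taking $R=\mathsf Ks$ and $p=q$ shows that $\to$ contains $=_{\mathcal T}$. The relation $\to$ is preserved by application on either side and by abstraction, because for fresh $w$ and every $p$,

$$
\begin{aligned}
R\,\underline p\,Q&=_\beta(\lambda w.RwQ)\,\underline p,\\
Q(R\,\underline p)&=_\beta(\lambda w.Q(Rw))\,\underline p,\\
\lambda z.R\,\underline p&=_\beta(\lambda wz.Rw)\,\underline p .
\end{aligned}
$$

Let $\preceq$ be the transitive closure of $\to$, and put ${\sim}={\preceq}\cap{\succeq}$. Then $\preceq$ is a preorder compatible with application and abstraction, and $\sim$ is a congruence containing $=_{\mathcal T}$. So $D=\Lambda(P)/{\sim}$ is a λ-model, partially ordered by $\preceq$.

(1) Every equation of $\mathcal T$ holds in $D$, since $=_{\mathcal T}$ is closed under substitution. Conversely, suppose that pure terms $s,t$ have the same interpretation in $D$. The environment $x\mapsto[x]$ gives $s\sim t$, so there is a $\to$-chain from $s$ to $t$. Replace every new constant in this chain by $\mathsf I=\lambda x.x$. Each step becomes a $\mathcal T$-equality, and the endpoints are unchanged. Hence $s=_{\mathcal T}t$.

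(2) Application is monotone by construction. Suppose $[s]d\le[t]d$ for all $d\in D$. Taking $d=[z]$ with $z$ fresh gives $sz\preceq tz$. Hence $\lambda z.sz\preceq\lambda z.tz$, which says that $\mathbf 1[s]\le\mathbf 1[t]$. If $\mathcal T$ contains η, then $\mathbf 1a=a$ for all $a\in D$, and extensionality follows by antisymmetry.

(3) If $p\le q$, then $\underline p\to\underline q$, with $R=\mathsf I$. Suppose, for a contradiction, that $\underline p\preceq\underline q$ but $p\not\le q$.

Choose a chain from $\underline p$ to $\underline q$, together with terms witnessing its steps. After substituting $\mathsf I$ for their free variables, we may assume that all these terms are closed. Take distinct fresh variables $x,y,w$. Replace each constant $\underline r$ by $y$ if $r\ge p$, and by $x$ otherwise. The chain now starts at $y$ and ends at $x$.

The set $\{r:r\ge p\}$ is upward closed. So each step becomes either a $\mathcal T$-equality or, up to $\mathcal T$-equality, a pair $(R'x,R'y)$. Delete the equalities. At least one step remains, since $\mathcal T$ is consistent. We obtain $n\geq 1$ and pure terms $t_0,\dots,t_n,R_1,\dots,R_n$, with free variables among $x,y$, such that

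$$
t_n=_{\mathcal T}y,\qquad t_0=_{\mathcal T}x,\qquad t_i=_{\mathcal T}R_ix,\qquad t_{i-1}=_{\mathcal T}R_iy\quad(1\le i\le n).
$$

The closed terms $M_i=\lambda xwy.R_iw$ satisfy $M_ixxy=_{\mathcal T}t_i$ and $M_ixyy=_{\mathcal T}t_{i-1}$. Thus $\mathcal T$ proves $(H_n)$, contrary to Theorem 2. Therefore $p\mapsto[\underline p]$ is an order embedding. ∎

Taking $P$ to be a two-element chain answers Selinger's question: no consistent λ-theory is order-incomplete.

## 6. The consistent idempotent identities

Let $\Sigma$ be a set of identities in operation symbols of positive arity. Call $\Sigma$ *idempotent* if it implies $f(x,\dots,x)=x$ for each of its symbols $f$. The systems $(H_n)$ are examples. A combinatory algebra *realizes* $\Sigma$ if the symbols can be interpreted by polynomial operations so that $\Sigma$ holds.

We use the following theorem of Valeriote and Willard [11].

> If an idempotent variety is not congruence $k$-permutable for any $k\ge2$, then it is interpretable in the variety of distributive lattices. That is, its operations can be interpreted by lattice terms so that its identities hold in every distributive lattice.

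Let $D_\infty$ be Scott's extensional λ-model built from the two-element chain.

**Theorem 5.** *For an idempotent set of identities $\Sigma$, the following are equivalent.*

1. *Some non-trivial combinatory algebra realizes $\Sigma$.*
2. *$\Sigma$ has a model on $\{0<1\}$ in which all operations are monotone.*
3. *$D_\infty$ realizes $\Sigma$.*

*In particular, for finite idempotent $\Sigma$ these conditions are decidable.*

*Proof.* (1)⇒(2). By Theorem 2, the variety defined by $\Sigma$ has no terms satisfying any $(H_n)$. By the Hagemann–Mitschke theorem, it is not $k$-permutable for any $k$. The Valeriote–Willard theorem then interprets it in the two-element lattice, whose term operations are monotone.

(2)⇒(3). Every idempotent monotone Boolean function is given by a lattice term. An identity true in the two-element lattice is true in all distributive lattices. It therefore suffices to show that $D_\infty$ is a distributive lattice whose meet and join are polynomial operations.

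Recall the construction [1, §18.2]. We have $D_0=\{0<1\}$, and $D_{k+1}$ is the poset of monotone maps $D_k\to D_k$. The model $D_\infty$ is the inverse limit along the projections $j_k\colon D_{k+1}\to D_k$ given by

$$j_0(f)=f(0),\qquad j_{k+1}(f)=j_k\circ f\circ i_k,$$

where $i_k\colon D_k\to D_{k+1}$ are the standard embeddings. By induction, each $D_k$ is a finite distributive lattice, with the operations of $D_{k+1}$ computed pointwise, and each $j_k$ is a lattice homomorphism.

Hence $D_\infty$ is a distributive lattice under coordinatewise operations. Directed suprema are also coordinatewise and each $D_k$ is finite, so meet and join are Scott-continuous. Every Scott-continuous operation on $D_\infty$ is represented by an element of $D_\infty$, and so is a polynomial operation.

(3)⇒(1) is immediate. Finally, for finite $\Sigma$, condition (2) can be checked by a finite search. ∎
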